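\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[british]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\sqs}{\sqsubseteq}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\depth}{depth}
\renewcommand{\leq}{\leqslant}
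\renewcommand{\geq}{\geqslant}

\title{Uniform growth in automorphism groups of\\ right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every finite set of outer automorphisms of a right-angled Artin group either generates a virtually nilpotent group, or has two short words generating a free semigroup. The bound on their length depends only on the number of vertices of the defining graph. In particular, the growth rates of the subgroups of exponential growth are uniformly bounded away from $1$. We also answer a question of Fioravanti and Kerr on simultaneous loxodromics for hyperbolic spaces.
\end{abstract}

\section{Introduction}

A finitely generated group $H$ has \emph{uniform exponential growth} if the growth rates $\omega(H,S)=\lim_k|B_S(k)|^{1/k}$ stay away from $1$ as $S$ ranges over its finite generating sets. This is usually proved by finding two words of bounded length in $S$ that generate a free semigroup, and the first step is often to find a short loxodromic for a suitable action. Results of this kind, covering whole families of subgroups at once, are known for hyperbolic groups \cite{Koubi,AL}, linear groups \cite{EMO,Breuillard} and mapping class groups \cite{Mangahas10,Mangahas13}. Fioravanti and Kerr \cite{FK} proved them for graph products, and so for right-angled Artin groups $A_\G$. They do not follow from acylindrical hyperbolicity alone \cite{SS}.

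Here we pass from $A_\G$ to its automorphisms. The groups $\Out(A_\G)$ interpolate between $\GL_n(\Z)$ and $\Out(F_n)$, and they contain all finitely generated special groups. They satisfy the Tits alternative, by work of Bestvina--Feighn--Handel \cite{BFH}, Charney--Vogtmann \cite{CV11} and Horbez \cite{Horbez}, but these proofs give no control on word length. Quantitative results have been obtained for pairs of Dehn twists of a free group \cite{CP10,Bering}, and Kropholler, Lyman and Ng \cite{KLN} proved a quantitative subgroup alternative for the automorphism groups of certain right-angled Artin groups. Our main result has no restriction on the graph or on the subgroup.

\begin{thmintro}\label{thm:main}
For every $n$ there is an integer $N=N(n)$ with the following property. If $\G$ has at most $n$ vertices and $S\subseteq\Out(A_\G)$ is finite, then exactly one of the following holds:
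\begin{enumerate}
\item $\langle S\rangle$ is virtually nilpotent;
\item two words of length at most $N$ in $S\cup S^{-1}$ freely generate a free semigroup.
\end{enumerate}
In the second case $\omega(\langle S\rangle,S)\geq 2^{1/N}$.
\end{thmintro}

\begin{rem*}
Heisenberg and Sol subgroups of $\GL_3(\Z)$ show that ``nilpotent'' cannot be replaced by ``abelian'', nor ``semigroup'' by ``group''. The dependence on $n$ is necessary, already for $\GL_n(\Z)$ \cite{GdlH}. We do not obtain short free \emph{subgroups} in the non-solvable case, nor product set growth in the sense of \cite{FK}.
\end{rem*}

The alternative passes to several related groups.

\begin{corintro}\label{cor:aut}
Theorem~\ref{thm:main} also holds, with $N$ depending only on $n$, for finite subsets of $\Aut(A_\G)$, of $A_\G\rtimes\Aut(A_\G)$, and of every mapping torus $A_\G\rtimes_\Phi\Z$.
\end{corintro}

As in \cite{Horbez}, the difficult case is that of a free product $G=A_1*\dots*A_k*F_r$, whose outer automorphisms act on the free splitting graph relative to $\A=\{[A_1],\dots,[A_k]\}$. Our proof has two parts. The first produces short positive loxodromics for this action; the terminology is recalled in Section~\ref{sec:prelim}.

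\begin{thmintro}\label{thm:lox}
There is $N=N(n)$ with the following property. Let $G$ be a right-angled Artin group on at most $n$ vertices, let $U\subseteq\Out(G)$ be a finite set acting trivially on $H_1(G;\Z/6)$, and let $\A$ be a maximal proper $\langle U\rangle$--invariant free factor system. Suppose that some element of $U$ is trivial on $\A$ and fixes no Grushko tree. Then, for some $1\leq k\leq N$, the set $U^k$ contains a loxodromic for the action on $\FS(G;\A)$.
\end{thmintro}

The proof in \cite{FK} combines two elements by choosing their exponents outside a small exceptional set. We combine many conjugates of one element, choosing exponents and conjugators at random. The exponents force a short path in $\FS(G;\A)$ to visit many prescribed regions, and the conjugators keep these regions apart.

The second part treats the situation in which every short word fixes a Grushko tree, so that no short word is loxodromic. This is the main obstacle for free products, since twists by elements of the $A_i$ have infinite order and fix such trees. Here we replace the $A_i$ by carefully chosen quotients, and find a lamplighter group generated by short words (Proposition~\ref{prop:twists}).

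Finally, we give a positive answer to \cite[Question~A.3]{FK}. This is independent of the rest of the paper.

\begin{thmintro}\label{thm:simul}
There is $M=M(k,\delta,\varepsilon)$ with the following property. Let $\langle g,h\rangle$ act on geodesic $\delta$--hyperbolic spaces $X_1,\dots,X_k$, so that on each of them $g$ or $h$ has stable translation length at least $\varepsilon>0$. Then $g^ph^q$ is loxodromic on every $X_i$ for some $1\leq p,q\leq M$.
\end{thmintro}

\textbf{Plan of the paper:} Section~\ref{sec:prelim} contains background and some lemmas on splittings and train tracks. Theorem~\ref{thm:lox} is proved in Section~\ref{sec:lox}, and groups of twists are studied in Section~\ref{sec:twists}. Section~\ref{sec:growth} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:aut}. Theorem~\ref{thm:simul} is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a right-angled Artin group on at most $n$ vertices. \emph{Bounded} means bounded in terms of $n$ alone, and a \emph{short} word is one of bounded length. Recall that a subgroup of index $q$ in $\langle S\rangle$ is generated by words of length less than $2q$ in $S^{\pm1}$.

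\subsection{Free factors and splittings}

By the theorems of Grushko and Kurosh, a proper free factor of $G$ is a right-angled Artin group on fewer vertices. A \emph{free factor system} is a set of conjugacy classes $\A=\{[A_1],\dots,[A_k]\}$, where $G=A_1*\dots*A_k*F_r$ and the $A_i$ are non-trivial. It \emph{carries} the subgroups and elements conjugate into some $A_i$, and it is \emph{proper} if it is not $\{[G]\}$. Systems form a lattice under the order $\sqs$ induced by inclusion. The quantity $\sum_i(2b_1(A_i)-1)$ is strictly monotone, so \emph{chains have at most $2n$ terms}. In particular, the meet $\B\wedge\phi\B\wedge\dots\wedge\phi^{2n}\B$ is $\phi$--invariant for every system $\B$ and every $\phi\in\Out(G)$.

Fix a proper system $\A$, and write $\Out(G;\A)$ for its stabiliser. Conjugates of the $A_i$ are called \emph{peripheral}. An element of $\Out(G;\A)$ is \emph{trivial on $\A$} if, for each $i$, it has a representative that is the identity on $A_i$. A \emph{relative factor} is a subgroup whose class belongs to a system $\B\sqsupseteq\A$; it inherits a peripheral structure.

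A \emph{splitting} is a non-trivial minimal $G$--tree with trivial edge stabilisers in which the $A_i$ are elliptic. Unless it is the domain of a train track map, its vertices are the points with non-trivial stabiliser or valence at least $3$. It then has at most $3n$ orbits of edges. It is a \emph{Grushko tree} if all non-trivial vertex stabilisers are peripheral. By convention, the Grushko tree of a peripheral subgroup is a point. The graph $\FS(G;\A)$ has the splittings as vertices, with two of them adjacent if one collapses onto the other. We say that a system is \emph{elliptic} in a splitting if all its factors are.

The system $\A$ is \emph{sporadic} if $G=A_1*A_2$ or $G=A_1*\Z$ is the associated decomposition. In that case $\Out(G;\A)$ fixes a Grushko tree with one orbit of edges. An element of $\Out(G;\A)$ is \emph{fully irreducible} if $\A$ is its only periodic proper system containing $\A$.

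The \emph{ideal points} of $G$ are the peripheral vertices and the ends of a Grushko tree; they do not depend on the tree. An ideal point determines a vertex or an end of every splitting, compatibly with collapses and automorphisms. Distinct ideal points never determine the same end.

\begin{thm}\label{thm:cited}
Let $\A$ be proper and not sporadic, with $G\neq\Z$.
\begin{enumerate}
\item $\FS(G;\A)$ is hyperbolic \cite{HM1,Horbez16}. There is $\varepsilon>0$ such that every element of $\Out(G;\A)$ with unbounded orbits has stable translation length at least $\varepsilon$ \cite[Theorems~A and~B]{HM3}.
\item A finitely generated subgroup of $\Out(G;\A)$ contains a fully irreducible element, unless some proper system strictly containing $\A$ has a finite orbit \cite{GH}.
\item A fully irreducible element has a power represented by a train track map on a Grushko tree, with positive transition matrix and stretch factor $\lambda>1$ \cite{BH,FM}.
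\end{enumerate}
\end{thm}

There are finitely many pairs $(G,\A)$ up to isomorphism, so the constants in part~(1) can be taken to depend only on $n$.

For a finite set $S$ of isometries of a space $X$, put $L(S)=\inf_{x}\max_{s\in S}d(x,sx)$.

\begin{thm}[Breuillard--Fujiwara {\cite[Theorems~1.4 and~13.1]{BrF}}]\label{thm:BrF}
There is an absolute constant $K$ such that the following hold when $X$ is geodesic and $\delta$--hyperbolic.
\begin{enumerate}
\item Some element of $S\cup S^2$ has stable translation length at least $L(S)-K\delta$.
\item If $1\in S=S^{-1}$ and $L(S)>K\delta$, then either $\langle S\rangle$ preserves a pair of points of $\partial X$, or two elements of $S^K$ freely generate a free semigroup.
\end{enumerate}
\end{thm}

\subsection{A congruence subgroup}

Let $\OO(G)$ be the kernel of the action of $\Out(G)$ on $H_1(G;\Z/6)$. If an element of $\OO(G)$ preserves the class of a free factor $B$, it restricts to an element of $\OO(B)$. The next lemma is a version of the aperiodicity theorems of Handel--Mosher \cite{HM20} and Guerch \cite{Guerch}. Using two primes makes the proof short.

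\begin{lem}\label{lem:aperiodic}
If $a\in\OO(G)$, every $a$--periodic conjugacy class of free factors is fixed by $a$.
\end{lem}
\begin{proof}
Let $B$ be a free factor and $E$ the set of elements conjugate into $B$. By Serre's lemma, $E$ determines $[B]$. If $\rho\colon G\to B$ is a retraction, then $g\in E$ exactly when $g$ is conjugate to $\rho(g)$. For every prime $p$, the group $G$ is conjugacy $p$--separable \cite{Toinet}, so $E$ is closed in the pro-$p$ topology.

Let $p\in\{2,3\}$. A representative of $a$ has $p$--power order on every characteristic finite $p$--quotient of $G$. Hence, if $a^{p^em}$ preserves $E$ and $p\nmid m$, then $a^{p^e}$ agrees with a power of $a^{p^em}$ on each such quotient, and so preserves $E$. The period of $[B]$ is thus a power of both $2$ and $3$.
\end{proof}

If $a$ fixes a Grushko tree $T$ that is not a line with free action, each representative $\Phi$ of $a$ acts on $T$ by a unique isometry with $\Phi(gx)=\Phi(g)\Phi(x)$. The next lemma holds for arbitrary non-trivial groups $A_i$.

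\begin{lem}\label{lem:graph}
Suppose that $k+r\geq2$, and that $a$ preserves each $[A_i]$, acts trivially on $H_1(F_r;\Z/3)$ and fixes a Grushko tree $T$. Then $a$ acts trivially on the quotient graph. Consequently, a representative fixing a non-peripheral vertex fixes all edges at that vertex, and a representative fixing an edge fixes an ideal point on each side of it.
\end{lem}
\begin{proof}
Attach a loop to each peripheral vertex of the quotient graph. We obtain an automorphism of a graph of rank at least $2$ without leaves, acting trivially on homology modulo $3$. Such an automorphism is trivial. The edges leaving a non-peripheral vertex lie in distinct orbits of oriented edges, which gives the second statement. For the last one, follow fixed edges either forever or up to a peripheral vertex.
\end{proof}

\subsection{Comparing Grushko trees}

Let $y$ be a Grushko tree, possibly with one extra orbit of points declared to be vertices, and let $T$ be a splitting. An equivariant map $\psi\colon y\to T$ is \emph{straight} if it sends vertices to vertices and edges to (possibly degenerate) geodesics.

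Suppose that $y$ collapses onto $x$, and regard the images of the vertices of $y$ as the vertices of $x$. For such a vertex $\nu$, with stabiliser $V$, let $Y_\nu\subseteq T$ be the image under $\psi$ of the preimage of $\nu$. It is a $V$--invariant subtree. Call a vertex of $Y_\nu$ \emph{special} if it is the image of a vertex lying over $\nu$, has valence at least $3$ in $Y_\nu$, or has non-trivial stabiliser in $V$.

\begin{lem}\label{lem:cover}
\begin{enumerate}
\item The edges of $Y_\nu$ incident to special vertices lie in boundedly many $V$--orbits. A segment of $Y_\nu$ with no special vertex in its interior lies in the image of an edge of $y$.
\item Let $y'$ be another Grushko tree collapsing onto $x$ and inducing the same vertices. There is a straight map $\psi'\colon y'\to T$ sending the preimage of each $\nu$ into $Y_\nu$. The image of each edge of $y'$ lies in a set $Y_\nu$, or in a set $Y_\nu\cup\psi(e)\cup Y_{\nu'}$ with $e$ an edge of $y$.
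\end{enumerate}
\end{lem}
\begin{proof}
The quotient $Y_\nu/V$ is a finite graph of groups with trivial edge groups and fundamental group $V$. Its first Betti number and its number of non-trivial vertex groups add up to at most $b_1(V)\leq n$. Each remaining leaf is the image of a vertex of $y$. This bounds the number of special vertices of the quotient and their valences. The image of an edge can neither stop nor branch off at a non-special vertex, which completes part~(1).

For part~(2), send each vertex over $\nu$ to a vertex of $Y_\nu$, equivariantly. For a peripheral vertex the choice is forced, and it does lie in $Y_\nu$. Each edge of $y'$ lies over a vertex or an edge of $x$, and in the latter case we let $e$ be the corresponding edge of $y$.
\end{proof}

We will often use that a geodesic covered by $m$ subtrees is a concatenation of at most $m$ segments, each contained in one of them.

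\subsection{Train tracks}

No uniformity is claimed in this subsection. The first step of the next proof is close to the study of filling paths in \cite{HM3}, and the homomorphism is the expansion factor of \cite{BFH97}.

\begin{prop}\label{prop:tt}
Let $\phi\in\Out(G;\A)$ be represented by a train track map $f\colon T\to T$ on a splitting, with positive transition matrix and stretch factor $\lambda>1$. Suppose that no proper $\phi$--invariant system containing $\A$ carries an element with a legal axis in $T$.
\begin{enumerate}
\item The element $\phi$ is loxodromic on $\FS(G;\A)$.
\item If $T$ is a Grushko tree, the stabiliser in $\Out(G;\A)$ of the attracting fixed point of $\phi$ has a homomorphism to $\R_{>0}$ sending $\phi$ to $\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Phi$ be the representative with $f(gx)=\Phi(g)f(x)$. A \emph{$j$--tile} is a translate of $f^j(e)$ for an edge $e$, and a \emph{leaf segment} is a subsegment of a tile. Every $(j+1)$--tile contains a translate of every $j$--tile. So any given leaf segment has a translate in every sufficiently long leaf segment.

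\smallskip
{\bf Step 1.} \emph{For each $m$ there is a bound on the length of a leaf segment whose edges lie in at most $m$ orbits of a vertex stabiliser $V$ of a splitting.}

It suffices to treat a tile $\sigma$. Let $\B$ be the system of vertex stabilisers of the splitting, and let $c$ bound the number of edges in each $f(e)$. The path $f^i(\sigma)$ contains a translate of $\sigma$. So there is a conjugate $V_i$ of $\Phi^i(V)$ such that the oriented edges of $\sigma$ lie in at most $2mc^i$ orbits of $V_i$. If $\sigma$ has more than $\prod_{i=0}^{2n}2mc^i$ edges, two of them, oriented along $\sigma$, lie in the same $V_i$--orbit for all $i\leq 2n$. As edge stabilisers are trivial, the element taking one to the other lies in every $V_i$. It has a legal axis, and it is carried by the invariant system $\B\wedge\dots\wedge\phi^{2n}\B$. This is a contradiction.

\smallskip
For a Grushko tree $y$, let $\depth(y)$ be the least $m$ for which there is a straight map $y\to T$ such that no image of an edge contains a leaf segment with more than $m$ edges.

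\smallskip
{\bf Step 2.} \emph{If $y,y'$ are Grushko trees, $\depth(y')$ is bounded above in terms of $f$, $\depth(y)$ and their distance in $\FS(G;\A)$.}

We may assume that $y$ and $y'$ have a common collapse. By Lemma~\ref{lem:cover}(2), it is enough to bound the length of a leaf segment in a subtree $Y_\nu$. The special vertices cut it into pieces with at most $\depth(y)$ edges each. By Lemma~\ref{lem:cover}(1), the pieces other than the first and last lie in boundedly many orbits of the stabiliser of $\nu$. Now apply Step~1.

\smallskip
{\bf Step 3.} \emph{We have $\depth(\phi^jy)\to\infty$ as $j\to+\infty$.}

Take $g\in G$ with a legal axis in $T$. The translation length of $\Phi^j(g)$ in $\phi^jy$ does not depend on $j$. So, for any straight map $\phi^jy\to T$, some period of the axis of $\Phi^j(g)$ in $T$ is covered by a fixed number of images of edges. This period has length comparable to $\lambda^j$ and consists of a fixed number of leaf segments.

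\smallskip
By Steps~2 and~3, $\phi$ has unbounded orbits. Part~(1) follows from Theorem~\ref{thm:cited}(1).

For part~(2), give $T$ the metric in which $f$ stretches edges by $\lambda$. Let $u$ fix the attracting point of $\phi$, and represent $u$ by a Lipschitz map $\bar u\colon T\to T$. This is a quasi-isometry with bounded cancellation. For a segment $\alpha$, write $[\bar u\alpha]$ for the tightened image. The trees $u\phi^jT$ stay at a uniform distance from the ray $(\phi^jT)_{j\geq0}$, so their depths tend to infinity. Considering the maps $\bar uf^j\colon u\phi^jT\to T$, we see that the segments $[\bar u\sigma]$, for $\sigma$ a tile, contain arbitrarily long leaf segments.

Now let $\alpha$ be any leaf segment. A long leaf segment in $[\bar u\sigma]$ contains $[\bar u\sigma']$ for a long subsegment $\sigma'\subseteq\sigma$, up to an error at the ends that depends only on $\bar u$. Since $\sigma'$ contains a translate of $\alpha$, it follows that $[\bar u\alpha]$ is itself a leaf segment, up to such an error.

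Finally, the ratio $|[\bar u\alpha]|/|\alpha|$ has a limit as the length of the leaf segment $\alpha$ tends to infinity. Indeed, cut $\alpha$ into $j$--tiles. Their frequencies converge by the Perron--Frobenius theorem, and cancellation at the cuts changes the ratio by $O(\lambda^{-j})$. The limit is positive and independent of the choice of $\bar u$. By the previous paragraph it is multiplicative in $u$, and it equals $\lambda$ for $u=\phi$.
\end{proof}

\section{Finding short loxodromics}\label{sec:lox}

This section proves Theorem~\ref{thm:lox}. It rests on the following notion.

\begin{defn}
A system $\CC$ strictly containing $\A$ \emph{detects} $a\in\Out(G;\A)$ with constant $\kappa$ if the following holds for every splitting $x$ and every $j\geq1$. If $\CC$ is not elliptic in any vertex of a path of length $\ell$ from $x$ to $a^jx$ in $\FS(G;\A)$, then $j\leq\kappa(\ell+1)$.
\end{defn}

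\begin{prop}\label{prop:detect}
Let $a\in\OO(G)$ be trivial on $\A$ and fix no Grushko tree. Then some system detects $a$ with a bounded constant.
\end{prop}

We first explain how to use this, and postpone its proof to Subsection~\ref{sub:detect}.

\subsection{Combining conjugates}

Let $U\subseteq\OO(G)$ be finite, and let $\A$ be a maximal proper $\langle U\rangle$--invariant system. We work in the lattice of systems containing $\A$. By Lemma~\ref{lem:aperiodic}, its only elements with a finite orbit are $\A$ and $\{[G]\}$. Positive words are allowed to be empty.

The next lemma adapts the escape from subvarieties of Eskin, Mozes and Oh \cite{EMO}.

\begin{lem}\label{lem:escape}
Let $\B_1,\dots,\B_M$ be proper and let $\CC\neq\A$. There is a positive word $w$ in $U$, of length bounded in terms of $n$ and $M$, such that $w\CC\not\sqs\B_i$ for all $i$.
\end{lem}
\begin{proof}
Let $Z_0$ be the set of systems lying below some $\B_i$. If $Z_t\not\subseteq u^{-1}Z_t$ for some $u\in U$, put $Z_{t+1}=Z_t\cap u^{-1}Z_t$. Each $Z_t$ is closed downwards and has at most $M^{2^t}$ maximal elements. Record how many of these there are at each height of the lattice, starting from the top. This vector has $2n$ entries, and it decreases lexicographically whenever the set shrinks. By K\"onig's lemma, the process stops at a time $t$ bounded in terms of $n$ and $M$.

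At that time $uZ_t\subseteq Z_t$ for all $u\in U$. Equality holds, as the two sets have the same vector. So $\langle U\rangle$ permutes the maximal elements of $Z_t$, which forces $Z_t\subseteq\{\A\}$. Thus $\CC\notin Z_t$. Since $Z_t$ is an intersection of sets $w^{-1}Z_0$ with $w$ positive of length at most $t$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:displacement}
Suppose that some $a\in U$ is trivial on $\A$ and fixes no Grushko tree. For every integer $D\geq1$ there is $N=N(n,D)$ such that each vertex of $\FS(G;\A)$ is moved by more than $D$ by some positive word in $U$ of length at most $N$.
\end{thm}
\begin{proof}
Let $\CC$ detect $a$ with a bounded constant $\kappa$. Put $m=2n(D+1)$, and choose an integer
\[ Q>m\big(2n2^m+\kappa(2D+1)+1\big). \]
Use Lemma~\ref{lem:escape} to choose positive words $h_1,\dots,h_Q$, one at a time, so that $h_q\CC$ does not lie below any proper join of some of $h_1\CC,\dots,h_{q-1}\CC$. Their lengths are bounded in terms of $n$ and $D$. Since chains have at most $2n$ terms, each proper system lies above $h_q\CC$ for fewer than $2n$ values of $q$.

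Fix a vertex $x$. Choose $g_1,\dots,g_m$ from the list $h_1,\dots,h_Q$ and $j_1,\dots,j_m$ from $\{1,\dots,Q\}$, uniformly and independently. Set
\[ w=g_1a^{j_1}\cdots g_ma^{j_m},\qquad u_i=g_1a^{j_1}\cdots a^{j_{i-1}}g_i,\]
and write $w=u_ia^{j_i}v_i$. Consider two events for each $i$.
\begin{enumerate}
\item[(a)] The system $u_i\CC$ lies below a proper join of some of $u_1\CC,\dots,u_{i-1}\CC$.
\item[(b)] There is a path of length at most $D$ from $x$ to $wx$, in no vertex of which $u_i\CC$ is elliptic.
\end{enumerate}
Conditioning on the choices before $g_i$, event~(a) has probability at most $2n2^m/Q$. For~(b), condition on everything except $j_i$, so that $u_i$ and $v_i$ are fixed. Suppose that the event occurs for two values $j<j'$. Translating the two paths by $u_i^{-1}$ and concatenating them, we join $a^jv_ix$ to $a^{j'}v_ix$ by a path of length at most $2D$ along which $\CC$ is never elliptic. Hence $j'-j\leq\kappa(2D+1)$, and (b) has probability at most $(\kappa(2D+1)+1)/Q$.

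By the choice of $Q$, there is a word $w$ for which none of these events occurs. Suppose that a path of length at most $D$ joins $x$ to $wx$. Every $u_i\CC$ is elliptic in one of its vertices, so a single vertex serves for $2n$ values of $i$. The successive joins of these $2n$ systems are proper, and they increase strictly as (a) fails. Together with $\A$ they form a chain with $2n+1$ terms, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lox}]
The hypothesis implies that $\A$ is not sporadic. Apply Theorem~\ref{thm:displacement} with $D>K\delta+1$, where $\FS(G;\A)$ is $\delta$--hyperbolic, and then Theorem~\ref{thm:BrF}(1).
\end{proof}

\subsection{Detecting a single automorphism}\label{sub:detect}

We start with a twisting number, in the spirit of \cite{CP12}.

\begin{lem}\label{lem:twist}
Let $\Phi$ represent $a$ and fix a non-peripheral element $c\neq1$. Suppose that there are ideal points $p,q$, other than the ends of the axis of $c$, with $\Phi p=p$ and $\Phi q=c^mq$ for some $m\neq0$. Then the least system containing $\A$ and carrying $c$ detects $a$ with constant $1$.
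\end{lem}
\begin{proof}
If $c$ is hyperbolic in $x$, project $p$ and $q$ to its axis. Let $\tau(x)$ be the signed distance from the first projection to the second, divided by the translation length of $c$. Let $x\to x'$ be a collapse with $c$ hyperbolic in both trees. It commutes with the projections and is weakly monotone on the axis. So, if $\tau(x)\in[i,i+1]$ with $i\in\Z$, then $\tau(x')\in[i,i+1]$. Finally, $\tau(ax)=\tau(x)-m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:detect}]
Among the relative factors whose class is preserved by $a$, choose $C$ with $b_1(C)$ minimal such that $a|_C$ fixes no Grushko tree of $C$. It is neither peripheral nor cyclic. Let $\B$ be a maximal proper $a$--invariant system of $C$ containing its peripheral system.

\smallskip
{\bf Case 1.} \emph{The system $\B$ is not sporadic.}

By Lemma~\ref{lem:aperiodic}, $a|_C$ is fully irreducible relative to $\B$. Represent a power of it by a train track map as in Theorem~\ref{thm:cited}(3). An element with a legal axis grows exponentially under iteration. By the minimality of $C$ and Lemma~\ref{lem:aperiodic}, it is not carried by any proper periodic system of $C$ containing the peripheral one. Proposition~\ref{prop:tt}(1) then shows that $a|_C$ is loxodromic on the relative free splitting graph of $C$, and its translation length is at least $\varepsilon(n)$ by Theorem~\ref{thm:cited}(1). On the splittings in which $C$ is not elliptic, passing to the minimal $C$--subtree is $1$--Lipschitz and commutes with $a$. So the least system containing $\A$ and carrying $C$ detects $a$.

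\smallskip
From now on $\B$ is sporadic. Then $a|_C$ fixes a splitting of $C$ with one orbit of edges. It does not flip this edge, by Lemma~\ref{lem:aperiodic} for an amalgam, and by the action on homology for an HNN extension. Choose a representative $\Phi$ of $a$ that preserves $C$ and fixes an edge, and let $B,B'$ be the stabilisers of the endpoints.

If the splitting is an HNN extension and $B=\langle c\rangle$ is cyclic and non-peripheral, then $C=\langle c,t\rangle$ with $\Phi(c)=c$ and $\Phi(t)=tc^m$ for some $m\neq0$. Lemma~\ref{lem:twist} applies with $p=tc^{\infty}$ and $q=t^{-1}c^\infty$, so we exclude this case.

By minimality, $a$ fixes Grushko trees $T_B$ and $T_{B'}$ of $B$ and $B'$, which we take to be translates of each other in the HNN case. So $\Phi$ acts on both. For a cyclic non-peripheral factor we let it act trivially. If $\Phi$ had a fixed point in each tree, we could blow up the splitting by attaching the edge at these points, and obtain an $a$--invariant Grushko tree of $C$. So we may assume that $\Phi$ translates along an axis $L\subseteq T_B$. It also fixes an ideal point $p$ of $B'$: this is clear if $T_{B'}$ is a point or a line, or if $\Phi$ is hyperbolic on it, and otherwise follows from Lemma~\ref{lem:graph}. Note that $p$ is not an ideal point of $B$.

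A \emph{turn} of $T_B$ is an ordered pair of distinct edges leaving a vertex. It is \emph{twisted} if its $B$--orbit is not preserved by $a$. By Lemma~\ref{lem:graph}, this can only happen at a peripheral vertex.

\smallskip
{\bf Case 2.} \emph{No turn of $L$ is twisted.}

Take $c\in B$ agreeing with $\Phi$ on one edge of $L$. Proceeding turn by turn, $c$ agrees with $\Phi$ on all of $L$, and hence $\Phi(c)=c$. The isometry $c^{-1}\Phi$ fixes $L$ pointwise. By Lemma~\ref{lem:graph}, it fixes an ideal point $q$ of $B$ that is not an end of $L$. Now apply Lemma~\ref{lem:twist}.

\smallskip
{\bf Case 3.} \emph{Some turn of $L$ is twisted.}

The iterates of a twisted turn $(e,e')$ lie in pairwise distinct $B$--orbits. To see this, let $A$ be the stabiliser of its vertex, and use the representative of $a$ that is the identity on $A$. It sends $e,e'$ to $\rho e,\rho'e'$ for some $\rho\neq\rho'$ in $A$, and its $j$--th power sends them to $\rho^je,\rho'^je'$. Since roots are unique in right-angled Artin groups, $\rho^j\neq\rho'^j$ for $j\neq0$.

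Let $\sigma\subseteq L$ be the segment between two consecutive twisted turns. Its iterates are $B$--translates of $\sigma$. Let $P$ be $\sigma$ extended by one edge of $L$ at each end, and put $P_j=\Phi^jP$. We say that $j$ \emph{occurs} in a subset of $T_B$ if this subset contains a $B$--translate of $P_j$. Two observations will be used repeatedly.
\begin{itemize}
\item A given pair of adjacent edges forms an end of a translate of $P_j$ for at most four values of $j$.
\item A point of a geodesic is interior to at most two translates of the $P_j$ contained in that geodesic, as each of them runs between consecutive twisted turns.
\end{itemize}
So, if a geodesic is cut into $m$ pieces, then all but $8m$ of the integers occurring in it occur in one of the pieces.

Let $\CC$ be the least system containing $\A$ and carrying the subgroup generated by the stabilisers of the two endpoints of $\sigma$. We show that it detects $a$. Let $x$ be a splitting in which $\CC$ is not elliptic. Then $B$ has a minimal subtree $x_B$, and $p$ has a projection $o_x\in x_B$. Choose a Grushko tree $y$ of $B$ collapsing onto $x_B$, with a marked vertex $o$ lying over $o_x$. Let $\xi$ be the repelling end of $L$. For a straight map $\psi\colon y\to T_B$, define
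\[ J(\psi)=\{j\in\Z\mid j \text{ occurs in the image of an edge, or in the ray }[\psi(o),\xi)\}. \]
Since $L$ is periodic, this set is bounded above and contains all sufficiently negative integers. So it has a well-defined \emph{index}
\[ |J(\psi)\cap\Z_{\geq0}|-|\Z_{<0}\setminus J(\psi)|. \]
Let $\tau(y,o)$ be the minimum of the index over all $\psi$. The minimum exists, because the ray from a fixed peripheral vertex to $\xi$ is covered by $[\psi(o),\xi)$ and by a number of images of edges that is independent of $\psi$.

\smallskip
{\bf Claim.} \emph{Up to a bounded error, $\tau(y,o)$ depends only on $x$.}

\smallskip
Given $\psi$ and another choice $(y',o')$, let $\psi'$ be as in Lemma~\ref{lem:cover}(2). The ray $[\psi'(o'),\xi)$ lies in the union of $[\psi(o),\xi)$ and one subtree $Y_\nu$. To bound $|J(\psi')\setminus J(\psi)|$, it therefore suffices to bound the number of integers outside $J(\psi)$ that occur in a given $Y_\nu$.

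Consider a translate of $P_j$ in $Y_\nu$, with $j\notin J(\psi)$. By Lemma~\ref{lem:cover}(1), the copy of $\sigma$ inside it contains a special vertex. Let $V$ be the stabiliser of $\nu$. A peripheral subgroup meeting $V$ non-trivially fixes $\nu$. As $\CC$ is not elliptic in $x$, some endpoint $v$ of this copy of $\sigma$ has trivial stabiliser in $V$. If $v$ is special, the turn at $v$ lies in one of boundedly many $V$--orbits. If not, it is the first twisted turn met along an unbranched segment of $Y_\nu$ leaving a special vertex, and again it lies in one of boundedly many $V$--orbits. By the first observation above, this leaves boundedly many values of $j$. The claim follows by symmetry.

\smallskip
Write $\tau(x)$ for any of these values. If $x$ collapses onto $x'$ and $\CC$ is elliptic in neither, a choice $(y,o)$ for $x$ is also a choice for $x'$. So $|\tau(x)-\tau(x')|$ is bounded. Since $\Phi$ fixes $p$ and $\xi$, transporting all choices by $\Phi^j$ gives choices for $a^jx$, and shifts each set $J(\psi)$ by $j$. Hence $\tau(a^jx)-\tau(x)-j$ is bounded, and $\CC$ detects $a$ with a bounded constant.
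\end{proof}

\section{Groups of twists}\label{sec:twists}

We now turn to the groups that Theorem~\ref{thm:displacement} does not cover.

\begin{prop}\label{prop:twists}
There is a bounded $N$ with the following property. Let $a,b\in\OO(G)$ be trivial on a proper system $\A$, with $z=[a,b]\neq1$. Suppose that every word of length at most $N$ in $a^{\pm1},b^{\pm1}$ fixes a Grushko tree. Then one of the pairs $\{a,za\}$ and $\{b,zb\}$ freely generates a free semigroup.
\end{prop}

Different words are allowed to fix different trees. By Lemma~\ref{lem:graph}, the system $\A$ is not empty. We will use the Nielsen realisation theorem of Hensel and Kielak \cite{HK}: for a free product of finitely generated groups, every finite group of outer automorphisms preserving the classes of the factors fixes a Grushko tree.

\subsection{Quotients of right-angled Artin groups}

Let $A$ be a right-angled Artin group on at most $n$ vertices, let $v$ be a vertex, and let $R$ be its normal closure. Then $A=R\rtimes A_0$, where $A_0$ is generated by the other vertices. The group $R$ is free on the set $\Omega$ of $A_0$--conjugates of $v$, and $\Omega\cong A_0/A_{\lk(v)}$ as an $A_0$--set.

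Let $R^{(j)}$ be the derived series of $R$, and put $P_j=A/R^{(j)}$. Let $X_j$ be the set of edges of the Cayley graph of $R/R^{(j)}$ with respect to $\Omega$. The group $P_j$ acts transitively on $X_j$, with stabiliser $A_{\lk(v)}$. Sending an element of $R$ to the $1$--chain of the path that it labels gives the Magnus embedding
\[ P_{j+1}\hookrightarrow\Z[X_j]\rtimes P_j. \]

\begin{lem}\label{lem:magnus}
\begin{enumerate}
\item For every prime $p$, each finite subset of $X_j$ injects into the quotient of $X_j$ by some normal subgroup of $p$--power index in $P_j$. In particular, an element of $P_j$ preserving a finite subset of $X_j$ fixes it pointwise.
\item Chains of pointwise stabilisers of subsets of $X_j$ have at most $n+1$ terms.
\end{enumerate}
\end{lem}
\begin{proof}
The group $P_0=A_0$ is residually $p$. If $P_j$ is residually $p$, its retract $A_{\lk(v)}$ is closed in the pro-$p$ topology, which is the first assertion of~(1). This in turn makes $\Z[X_j]\rtimes P_j$, and hence $P_{j+1}$, residually $p$. The second assertion follows, since the size of a finite orbit is a power of every prime.

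For~(2), we may assume that the non-empty subsets in question contain the edge labelled $v$ at the identity. The pointwise stabiliser then consists of the elements of $A_0$ that fix certain elements of $\Omega$ and certain elements of $R/R^{(j)}$. Each element of the free solvable group $R/R^{(j)}$ lies in the subgroup generated by a unique minimal finite subset of $\Omega$. By~(1), applied to $X_0=\Omega$, it is fixed exactly when this subset is fixed pointwise. So the stabiliser is an intersection of parabolic subgroups of $A_0$, and hence is parabolic \cite{AM}. Chains of these have at most $n$ terms.
\end{proof}

\subsection{Rotations}

Write $G=A_1*\dots*A_k*F_r$. For each $i$, choose representatives of $a$ and of $b$ that are the identity on $A_i$. These two $k$--tuples generate a subgroup $\widehat H\leq\Aut(G)^k$, which is a central extension of $\langle a,b\rangle$. We keep the names $a,b,z$ for the corresponding elements of $\widehat H$.

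Given a tuple $Q=(Q_1,\dots,Q_k)$ of quotients of the $A_i$, set
\[ G_Q=(Q_1\times\Z/2)*\dots*(Q_k\times\Z/2)*F_r. \]
The groups $\Z/2$ only serve to keep the factors non-trivial. An automorphism $\Phi$ of $G$ that conjugates each $A_i$ by some $g_i$ induces an automorphism of $G_Q$: it conjugates the $i$--th factor by the image of $g_i$, and on $F_r$ it is $\Phi$ followed by the map $G\to G_Q$. This is well defined, since $g_i$ is unique up to the centre of $A_i$, and it respects composition. Let $\widehat H_Q$ be the resulting image of $\widehat H$ in $\Aut(G_Q)^k$.

The following discussion applies to $G$ and to every $G_Q$. By Lemma~\ref{lem:graph}, a subgroup fixing a Grushko tree also fixes one in which \emph{every vertex is peripheral}, obtained by collapsing a forest. We only use such trees in this section. Their vertex set is the set of peripheral subgroups, and they have at most $n$ orbits of edges.

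Let $w=(\Phi_1,\dots,\Phi_k)$ fix such a tree $T$, and let $v_i$ be the vertex of the $i$--th factor. For each edge $e$ leaving $v_i$, there is a unique element $\rho_e(w)$ of that factor such that $\rho_e(w)\Phi_i$ fixes $e$. We call these the \emph{rotations} of $w$. Each $\rho_e$ is a homomorphism on the stabiliser of $T$, and $\rho_{\alpha e}=\alpha\rho_e\alpha^{-1}$ for $\alpha$ in the factor. We need three further properties.

\begin{enumerate}
\item[(R1)] The rotations at $v_i$ are exactly the elements $\alpha$ of the $i$--th factor for which $\alpha\Phi_i$ fixes a second peripheral subgroup. So they form finitely many conjugacy classes, which do not depend on $T$ and do not change when $w$ is conjugated in $\widehat H$. If $w$ fixes a Grushko tree of $G$, it also fixes one of $G_Q$, and its rotations there are the conjugates of the images of its rotations in $G$.
\item[(R2)] If all rotations of $w$ are trivial, then $w=1$.
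\item[(R3)] The element $w$ preserves the orbit of an ordered pair of vertices if and only if $\rho_e(w)=\rho_{e'}(w)$ for every turn $(e,e')$ of the geodesic between them, once this turn is translated to some $v_i$.
\end{enumerate}

For (R1), an isometry fixing $v_i$ and another vertex fixes an edge at $v_i$; the tree for $G_Q$ is obtained by changing the vertex groups in the same graph of groups. For (R2) and (R3), recall that two representatives of an outer class that agree on one edge are equal. Hence a representative fixing an edge fixes the next edge of a path exactly when the two rotations at the turn agree.

\subsection{A lamplighter group}

\begin{proof}[Proof of Proposition~\ref{prop:twists}]
{\bf Step 1.} \emph{Choosing the quotient.}

By (R2), $z$ has a non-trivial rotation. Kill the standard generators of the $A_i$ one at a time, and stop just before all rotations of $z$ become trivial. The factors are now right-angled Artin groups $A,Q_2,\dots,Q_k$, where we have reordered them so that the next generator $v$ to be killed lies in the first. The rotations of $z$ in $Q_2,\dots,Q_k$ are trivial. Those in $A$ lie in the normal closure $R$ of $v$, and are not all trivial.

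Let $j$ be maximal such that they all lie in $R^{(j)}$, and write $P=P_j$ and $X=X_j$. For $t\geq0$, let $A(t)$ be the image of $A$ in $(\Z/2^t)[X]\rtimes P$, so that $A(0)=P$. Let $t\geq1$ be minimal such that some rotation of $z$ survives in $A(t)$. Put
\[ Q=(A(t),Q_2,\dots,Q_k),\qquad Q^-=(A(t-1),Q_2,\dots,Q_k). \]
The kernel $M$ of $A(t)\to A(t-1)$ is an elementary abelian $2$--group contained in $(\Z/2^t)[X]$.

By (R2), $z$ is trivial in $\widehat H_{Q^-}$, so this group is abelian. Consider a word of length at most $N$ representing an element of $[\widehat H,\widehat H]$. It fixes a Grushko tree and is trivial in $\widehat H_{Q^-}$. So its rotations in $G_Q$ lie in $M$ at the first factor and are trivial at the others. By (R2), it has order at most $2$ in $\widehat H_Q$.

\smallskip
{\bf Step 2.} \emph{The commutator subgroup $K$ of $\widehat H_Q$ is an elementary abelian $2$--group.}

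Let $K_s\leq K$ be generated by the conjugates of $z$ by words of length at most $s$. Put $s_0=4n^2(n+2)+1$ and $N=4s_0+8$. By Step~1, the generators of $K_{s_0}$ and their pairwise products have order at most $2$. So $K_{s_0}$ is finite, and it fixes a Grushko tree $T$ of $G_Q$.

Let $e,e'$ be among a fixed set of representatives for the orbits of edges leaving some $v_i$; there are at most $4n^2$ such pairs. For $s\leq s_0$, the set
\[ \{\alpha\mid\rho_e=\rho_{\alpha e'}\text{ on }K_s\} \]
is either empty or a coset of the centraliser of $\rho_{e'}(K_s)$. At the first factor $\rho_{e'}(K_s)\leq M$, and at the others it is trivial. By Lemma~\ref{lem:magnus}(1), the centraliser of a subset of $M$ is the preimage of the pointwise stabiliser of the union of its supports in $X$. By Lemma~\ref{lem:magnus}(2), each of the above sets therefore takes at most $n+2$ values as $s$ increases. So, for some $s<s_0$, none of them changes between $s$ and $s+1$.

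By (R3), the groups $K_s$ and $K_{s+1}$ then fix the same set $\Sigma$ of $G_Q$--orbits of ordered pairs of peripheral subgroups. For $h\in\{a^{\pm1},b^{\pm1}\}$ we have $hK_sh^{-1}\leq K_{s+1}$, and hence $\Sigma\subseteq h\Sigma$. So $\Sigma$ is invariant under $\widehat H_Q$, and the normal closure $K$ of $z$ fixes every element of $\Sigma$. Now $\Sigma$ contains the orbits of the edges of $T$, and $T$ is determined by these pairs. Thus $K$ fixes $T$. By (R1), the homomorphisms $\rho_e$ send all conjugates of $z$ into $M$ or to the identity. Step~2 follows from (R2).

\smallskip
{\bf Step 3.} \emph{The group $K$ is infinite.}

Suppose not. Let $\ell$ bound the size of the support of a rotation of $z$ in $M$, and choose a prime $p>\ell|K|$. By Lemma~\ref{lem:magnus}(1), there are a finite $p$--quotient $\overline P$ of $P$ and a corresponding finite quotient $\overline X$ of $X$ into which the support of some non-trivial rotation of $z$ injects. Let $\overline Q$ consist of the image of $A$ in $(\Z/2^t)[\overline X]\rtimes\overline P$, followed by $k-1$ trivial groups.

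The factors of $G_{\overline Q}$ are finite, so $a$ and $b$ have finite order in $\widehat H_{\overline Q}$ by (R2). The commutator subgroup of $\widehat H_{\overline Q}$ is a quotient of $K$. Hence $\widehat H_{\overline Q}$ is finite, and it fixes a Grushko tree. By (R1), this tree has an edge $e$ for which $\mu=\rho_e(z)$ is a non-zero element of $(\Z/2^t)[\overline X]$, supported on at most $\ell$ points.

Put $\alpha=\rho_e(a)$ and $\beta=\rho_e(b)$, ignoring their $\Z/2$ coordinates. Then $\mu=[\alpha,\beta]$ has at most $|K|$ conjugates under $\langle\alpha,\beta\rangle$. The union of their supports is an invariant set with fewer than $p$ points. As $\langle\alpha,\beta\rangle$ acts on $\overline X$ through a $p$--group, it fixes every point $x$ in the support of $\mu$. But then the coefficient of $x$ defines a homomorphism $\langle\alpha,\beta\rangle\to\Z/2^t$, which must vanish on the commutator $\mu$. This is a contradiction.

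\smallskip
{\bf Step 4.} \emph{Conclusion.}

By Step~2, $K$ is a module over $\mathbb{F}_2[a^{\pm1},b^{\pm1}]$, generated by $z$. By Step~3, $z$ cannot be annihilated both by a non-zero polynomial in $a$ and by one in $b$. Say that no non-zero polynomial in $a$ annihilates $z$. A positive word of length $m$ in $a$ and $za$ equals $(\pi(a)\cdot z)\,a^m$ in $\widehat H_Q$, where the coefficients of the polynomial $\pi$ record its letters.

Suppose that two such words are equal in $\Out(G)$. Then they differ by a central element of $\widehat H_Q$. In particular they act in the same way on $K$, so they have the same length. Their difference $(\pi-\pi')(a)\cdot z$ is then annihilated by $a-1$, which forces $\pi=\pi'$.
\end{proof}

\section{Growth in automorphism groups}\label{sec:growth}

We say that a finite set has a \emph{short free pair} if two short words in its elements and their inverses freely generate a free semigroup. This property lifts along homomorphisms, and it passes from a set of short words to the original set.

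We use two facts about linear groups. By Breuillard's uniform Tits alternative \cite{Breuillard}, a finite subset of $\GL_m(\Z)$, with $m\leq n$, has a short free pair unless it generates a virtually solvable group. By Mal'cev's theorem, a virtually solvable subgroup of $\GL_m(\Z)$ has a subgroup of bounded index that is triangularisable over $\mathbb{C}$.

\subsection{Solvable subgroups}

Call a subgroup of $\Out(G)$ \emph{unipotent} if it acts on $H_1(G;\Z)$ by unipotent matrices. The group $\Out(G)$ has finite virtual cohomological dimension \cite{CV09}. Let $h\geq1$ bound this dimension for all graphs with at most $n$ vertices.

Let $I_1\geq I_2\geq\dots$ be the Johnson filtration of $\Out(G)$, where $I_1$ is the kernel of the action on $H_1(G;\Z)$. These normal subgroups have trivial intersection. Each $I_c/I_{c+1}$ is free abelian of finite rank, and as a module it is a subquotient of $\operatorname{Hom}(H_1(G),\gamma_{c+1}G/\gamma_{c+2}G)$ \cite{Toinet,Wade}. It follows that the image of a unipotent subgroup in $\Out(G)/I_c$ is finitely generated, torsion-free and nilpotent.

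For a finite set $X\subseteq\Out(G)$, let $X^\sharp$ be the set of conjugates of the commutators $[x,x']$, with $x,x'\in X$, by words of length at most $h+1$ in $X^{\pm1}$.

\begin{lem}\label{lem:unipotent}
\begin{enumerate}
\item A virtually solvable unipotent subgroup is finitely generated and nilpotent, with Hirsch length and nilpotency class at most $h$.
\item Suppose that $H=\langle X\rangle$ is not solvable and that $[H,H]$ is unipotent. Then $\langle X^\sharp\rangle$ is not virtually solvable.
\end{enumerate}
\end{lem}
\begin{proof}
A subgroup as in~(1) is torsion-free, so its Hirsch length is at most its cohomological dimension, which is at most $h$. The Hirsch lengths of its images modulo $I_c$ therefore stabilise. From then on the maps between these torsion-free images are isomorphisms, so the subgroup is isomorphic to one of them.

For~(2), let $K_s$ be generated by the conjugates of the $[x,x']$ by words of length at most $s$, and suppose that $K_{h+1}$ is virtually solvable. By~(1), $K_s$ and $K_{s+1}$ have the same Hirsch length for some $s\leq h$. Thus $H$ commensurates $K_s$. In the image of $[H,H]$ modulo $I_c$, the isolator of the image of $K_s$ is then an $H$--invariant subgroup of class at most $h$. It contains the $[x,x']$, so it is the whole image. As $c$ is arbitrary, $[H,H]$ is nilpotent, a contradiction.
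\end{proof}

\begin{prop}\label{prop:solvable}
Theorem~\ref{thm:main} holds when $\langle S\rangle$ is virtually solvable.
\end{prop}
\begin{proof}
Passing to a subgroup of bounded index, we may assume that $H=\langle S\rangle$ has triangularisable image in $\GL(H_1(G;\mathbb{C}))$. Then $H'=[H,H]$ is unipotent, and Lemma~\ref{lem:unipotent}(1) applies to it. The group $H$ acts by commuting matrices on the torsion-free part $\Z^d$ of $H'/[H',H']$, where $d\leq h$.

If all eigenvalues of all $s\in S$ have modulus at most $1$, they are roots of unity. Then a finite-index subgroup of $H$ containing $H'$ is nilpotent modulo $[H',H']$, and so it is nilpotent by P.~Hall's criterion.

Otherwise some $s\in S$ has an eigenvalue $\lambda$ with $|\lambda|>1$. The characteristic polynomial is monic, integral and of bounded degree, so $|\lambda|^m\geq2$ for a bounded $m$. Choose a common eigenfunctional $\chi\colon\Z^d\to\mathbb{C}$ for $H$, with eigenvalue $\lambda$ for $s$. It is non-zero on some commutator $z$ of two elements of $S$. Two equal positive words in $s^m$ and $zs^m$ have the same length, since $s$ has infinite order modulo $H'$. Applying $\chi$ to their difference gives $\sum_i\epsilon_i\lambda^{mi}=0$, where $\epsilon_i\in\{0,\pm1\}$ compares their letters. So every $\epsilon_i$ vanishes, and the words are identical.
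\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two alternatives exclude each other. By Proposition~\ref{prop:solvable}, it remains to find a short free pair when $\langle S\rangle$ is not virtually solvable. We argue by induction on the number of vertices of $\G$, the case of one vertex being trivial. Put $G=A_\G$.

Suppose first that $\G$ is connected. By Charney and Vogtmann \cite[Theorem~4.2 and Proposition~4.4]{CV09}, a finite-index subgroup of $\Out(G)$ maps with abelian kernel to a finite product of groups of the form $\GL_m(\Z)$, with $m\leq n$, or $\Out(A_\Delta)$, with $\Delta$ a proper induced subgraph of $\G$. Replace $S$ by short generators for the intersection of $\langle S\rangle$ with this subgroup. The image in one of the factors is not virtually solvable. We conclude by Breuillard's theorem or by induction.

Now suppose that $\G$ is disconnected, so that the Grushko decomposition of $G$ gives a proper $\Out(G)$--invariant system. By Breuillard's theorem, we may assume that $\langle S\rangle$ has virtually solvable image in $\GL(H_1(G;\Z))$. So there is a finite set $X$ of short words generating a finite-index subgroup that lies in $\OO(G)$ and has unipotent commutator subgroup. Define
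\[ X_0=X^\sharp,\qquad X_{s+1}=X_s^\sharp,\qquad H_s=\langle X_s\rangle. \]
Then $H_{s+1}\leq[H_s,H_s]$. By Lemma~\ref{lem:unipotent}(2), no $H_s$ is virtually solvable. For bounded $s$, the set $X_s$ consists of short words.

Choose systems $\A_0\sqs\A_1\sqs\dots$ such that $\A_s$ is a maximal proper $H_s$--invariant system. For some $s\leq2n(h+2)$ we have $\A_s=\A_{s+h+2}$; call this system $\A$. By Lemma~\ref{lem:aperiodic}, $H_s$ preserves the class of each factor of $\A$. By induction, we may assume that its restriction to each factor is virtually solvable. These restrictions are unipotent, so they are nilpotent of class at most $h$. Therefore $H=H_{s+h}$ is trivial on $\A$.

The set $X_{s+h}$ contains two elements that do not commute. If all sufficiently short words in them fix Grushko trees, Proposition~\ref{prop:twists} provides a short free pair. Otherwise, add to $X_{s+h}$ a short word that fixes no Grushko tree. Then $\A$ is not sporadic. By Theorems~\ref{thm:displacement} and~\ref{thm:BrF}(2), either there is a short free pair, or $H$ preserves a pair of points in $\partial\FS(G;\A)$.

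It remains to exclude the last possibility. The system $\A$ is also maximal for the finitely generated group $H_{s+h+2}$, which lies in the second derived subgroup $H''$. By Lemma~\ref{lem:aperiodic} and Theorem~\ref{thm:cited}(2), $H''$ contains a fully irreducible element $\phi$. After passing to a power, Proposition~\ref{prop:tt} applies to $\phi$. So $\phi$ is loxodromic, and its fixed points are the given pair. The group $[H,H]$ fixes both points, and hence has a homomorphism to $\R_{>0}$ that is non-trivial on $\phi$. This contradicts $\phi\in H''$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
Let $(g,\Phi)\in A_\G\rtimes\Aut(A_\G)$ act on $A_\G*\langle s\rangle*\langle t\rangle$ by $\Phi$ on $A_\G$, by fixing $s$, and by $t\mapsto tg$. An inner automorphism that fixes $s$ and preserves $A_\G$ is trivial. So this embeds $A_\G\rtimes\Aut(A_\G)$ in the outer automorphism group of a right-angled Artin group with two more vertices. A mapping torus maps to $A_\G\rtimes\Aut(A_\G)$ with central kernel, so a subgroup of it is virtually nilpotent whenever its image is.
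\end{proof}

\appendix

\section{Simultaneous loxodromics on hyperbolic spaces}

Theorem~\ref{thm:simul} is known for trees \cite[Theorem~A.1]{FK}. The proof given there relies only on the description of elliptic products in \cite[Section~2.2]{FK}, and it applies equally to real trees. We reduce to this case.

\begin{proof}[Proof of Theorem~\ref{thm:simul}]
Suppose that the theorem fails. For each $j$, take a counterexample for $M=j^2$ and replace $g,h$ by their $j$--th powers. We get elements $g_j,h_j$ acting on spaces $X_{ij}$, such that no product $g_j^ph_j^q$ with $1\leq p,q\leq j$ is loxodromic on all of them. The larger of their two stable translation lengths on $X_{ij}$ is some $t_{ij}\geq j\varepsilon$. All limits below are taken along a fixed non-principal ultrafilter in $j$.

Call $i$ \emph{near} if, for some fixed $e\geq1$, the ratio $L(\{g_j^e,h_j^e\})/t_{ij}$ has a finite limit, where $L$ is computed in $X_{ij}$. The same then holds for multiples of $e$. After replacing $g_j,h_j$ by a fixed common power, we may assume that $e=1$ works for every near $i$. For each fixed $p,q$, the product $g_j^ph_j^q$ still fails for all large $j$.

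If $i$ is not near, then $L(\{g_j^p,h_j^q\})/t_{ij}\to\infty$ for all fixed $p,q\geq1$. By Theorem~\ref{thm:BrF}(1), some word of length at most $2$ in $g_j^p$ and $h_j^q$ has stable translation length much larger than $t_{ij}$. It cannot be a power of $g_j$ or $h_j$. So $g_j^ph_j^q$ is loxodromic on $X_{ij}$ for almost all $j$.

If $i$ is near, rescale $X_{ij}$ by $1/t_{ij}$ and take an ultralimit, based at points $x_{ij}$ that almost realise $L(\{g_j,h_j\})$. This is a real tree on which the limits $g,h$ act, at least one of them loxodromically. By the result for trees, there are $p,q\geq1$ such that $g^ph^q$ is loxodromic on all these trees. Put $w_j=g_j^ph_j^q$. For each near $i$, the difference
\[ d(x_{ij},w_j^2x_{ij})-d(x_{ij},w_jx_{ij}) \]
is at least a positive multiple of $t_{ij}$ for almost all $j$. It therefore exceeds any given multiple of $\delta$, which makes $w_j$ loxodromic on $X_{ij}$. So $w_j$ is loxodromic on all the spaces for almost all $j$, a contradiction.
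\end{proof}

\end{document}
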